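\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{ex}[defn]{Example}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{rem}[defn]{Remark}

\title{Surface group odometers and orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every free $\Z^{2}$-odometer is topologically orbit equivalent to an
action of $\Z$. We prove the counterpart of this fact for surfaces of
negative Euler characteristic $\chi$: every free odometer of the
fundamental group, defined by normal subgroups, has exactly the same
orbits as a free action by homeomorphisms of the free group of rank
$1-\chi$. No null or meagre set is discarded. The same holds for a large
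class of cyclic HNN extensions of free groups. As a consequence, an
amalgam of two finitely generated free groups over an infinite cyclic
subgroup which is maximal cyclic in one of them is treeable, and so is
measure equivalent to a free group.
\end{abstract}

\section{Introduction}

We begin with the definitions. All actions are actions of countable
groups by homeomorphisms, unless we say otherwise, and we write them on
the right. An action is \emph{free} if every stabilizer is trivial and
\emph{minimal} if every orbit is dense.

\begin{defn}
\label{intro:odometer}
Let $N_{1} \supseteq N_{2} \supseteq \cdots$ be finite-index normal
subgroups of an infinite group $G$, with trivial intersection. Put
$X_{m} = G/N_{m}$ and let $X$ be the inverse limit of these finite
groups. The action of $G$ on $X$ by right translation is called a
\emph{$G$-odometer}.
\end{defn}

Such an action is free and minimal, $X$ is a Cantor set, and the Haar
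measure $\mu$ is the only invariant probability measure \cite{CP}.
Note that normality and trivial intersection are part of our definition.

\begin{defn}
Two actions, on spaces $X$ and $Y$, are \emph{orbit equivalent} if some
homeomorphism from $X$ to $Y$ carries each orbit of the first onto an
orbit of the second. For free actions, the orbit equivalence is
\emph{continuous} if the two cocycles which record the corresponding
group elements are continuous.
\end{defn}

Giordano, Putnam and Skau classified the minimal actions of $\Z$ on the
Cantor set up to orbit equivalence \cite{GPS1}. With Matui, they showed
that every free, minimal action of $\Z^{2}$, and then of $\Z^{d}$, on
the Cantor set is orbit equivalent to an action of $\Z$
\cite{GMPS1, GMPS2}. For $\Z^{d}$-odometers, the classification and its
relation with cohomology are made explicit in \cite{GPS3}, which is our
starting point. Recent work in the direction of other amenable groups
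includes \cite{GL} and \cite{KJ}.

These theorems say that orbit equivalence forgets the dimension of the
acting group. Continuous orbit equivalence does not: for odometers of
finitely generated groups, it forces the groups to be commensurable
\cite{CM}. It is natural to ask whether the dimension can also be
forgotten when the group is not amenable. In the measurable category
there is rigidity for odometers of groups with property (T) \cite{Io},
while all free, probability measure preserving actions of surface groups
are treeable, by a theorem of Conley, Gaboriau, Marks and Tucker-Drob
\cite{CGMT}. With a lemma of Hjorth \cite{Hj}, this shows that the
ergodic ones are measurably orbit equivalent to actions of free groups.
Both steps discard null sets and produce maps which are only measurable.
The topological methods of \cite{GPS2, GMPS1}, on the other hand, work
by showing that the orbit relation is orbit equivalent to an
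AF-relation, which is impossible for an odometer of a non-amenable
group.

Our first result is a topological theorem for surface groups.

\begin{thm}
\label{intro:surface}
Let $G$ be the fundamental group of a closed surface of Euler
characteristic $\chi < 0$. Every $G$-odometer is orbit equivalent to a
free, minimal action of the free group of rank $1 - \chi$.
\end{thm}

For the torus, where $\chi = 0$, the same statement is the result on
$\Z^{2}$-odometers contained in \cite{GMPS1, GPS3}. Our proof does not
use planarity, and it applies to the following groups.

\begin{defn}
\label{intro:admissible}
Let $F$ be the free group on $a_{1}, \ldots, a_{n}$, where $n \geq 2$.
Let $u, v$ be non-trivial elements of $F$ such that $u$ is not a proper
power and no non-trivial power of $u$ is conjugate in $F$ to a power of
$v$. We call
\[
G = \gen{ a_{1}, \ldots, a_{n}, t \mid t^{-1} u t = v }
\]
an \emph{admissible extension} of $F$.
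\end{defn}

Changing $t$ and relabelling or inverting generators, we may and do
assume that $u$ and $v$ are cyclically reduced and that the first letter
of $u$ is $a_{1}$.

\begin{thm}
\label{intro:main}
Let $G$ be an admissible extension of a free group of rank $n$ and let
$X$ be any $G$-odometer. There is a homeomorphism $s$ of $X$ such that
$s, a_{2}, \ldots, a_{n}$ generate a free action of the free group of
rank $n$, whose orbits are exactly the orbits of $G$. Outside a closed
set of Haar measure zero, $s$ agrees locally with elements of $G$.
\end{thm}

Thus the two generators $a_{1}$ and $t$, together with the relation,
can be traded for a single homeomorphism.

There is also a consequence in the measurable category. Recall that a
group is \emph{treeable} if it has a free, probability measure
preserving action whose orbits are, almost everywhere, the components
of an acyclic Borel graph.

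\begin{cor}
\label{intro:ME}
Let $F', F''$ be finitely generated free groups and let $u \in F'$ and
$v \in F''$ be non-trivial, with $u$ not a proper power. Then
$F' *_{u=v} F''$ is treeable and is measure equivalent to a free group.
The same is true of every admissible extension.
\end{cor}

The question of which cyclic amalgams of free groups, and which limit
groups, have this property goes back to Gaboriau \cite{Ga2}. The closest
results that we know are those of \cite{Ga2}, which include amalgams
over boundary words of orientable surfaces, and those of Bridson,
Tweedale and Wilton \cite{BTW} and of \cite{CGMT}, on elementarily free
groups. The corollary includes the double of a free group along any
word which is not a proper power.

The proof has three steps. The $2$-cells in the Cayley complex of $G$
are arranged in infinite corridors. In Section 3, we give the corridors
levels, so that each has neighbours of a higher level. This uses the
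equicontinuity of the odometer and the malnormality of $\gen{u}$ in $F$.
In Section 4, we use the levels to collapse all $2$-cells, which leaves
a spanning tree in every orbit. For surfaces, this is an instance of the
duality between one-ended forests and spanning trees used in
\cite{CGMT}. The edges of our trees form the union of an open set and a
very small compact set. In Section 5, we slide these edges until they
form the Schreier graph of a continuous action. Sliding edges is the
method of \cite{Ga1, Hj}, and the idea that a small closed set can be
absorbed comes from \cite{GPS2}. The consequences are collected in
Section 6.

We stress two limitations. We do not settle whether every free, minimal
action of an amenable group on the Cantor set is orbit equivalent to an
action of $\Z$. Nor do we treat minimal actions of surface groups other
than odometers.

\section{Odometers and corridors}

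From here to the end of Section 5, $G$ is an admissible extension of $F$
and $X$ is a $G$-odometer. We write $a$ for $a_{1}$.

We say that $g \in G$ is \emph{transverse} if
$\gen{u} \cap g \gen{u} g^{-1}$ is trivial.

\begin{lemma}
\label{cor:transverse}
\begin{enumerate}
\item Every element of $F \setminus \gen{u}$ and of $Ft^{-1}$ is
transverse.
\item If $g$ is transverse, then no non-trivial power of $u$ commutes
with $gug^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A maximal cyclic subgroup of a free group is malnormal, and
$ft^{-1} \gen{u} t f^{-1} = f \gen{v} f^{-1}$ for $f$ in $F$. This gives
the first part.

In the Bass--Serre tree of $G$, the edge $g\gen{u}$ goes from $gF$ to
$gtF$. The first part says that the stabilizer of an edge meets
trivially the stabilizer of every other edge incident with its initial
vertex. Hence, for $k \neq 0$, the subtree fixed by $u^{k}$ consists of
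edges with the common terminal vertex $tF$. The centralizer of $u^{k}$
preserves this subtree and its orientation, so it lies in the free group
$tFt^{-1}$ and is cyclic. If it contains $gug^{-1}$, then $gug^{-1}$ and
$u$ have a common non-trivial power.
\end{proof}

Let $E = X \times \{ a_{1}, \ldots, a_{n}, t \}$. We regard $(x,c)$ as
an edge with origin $x$ and terminus $xc$, so that each orbit becomes a
copy of the Cayley graph of $G$. Paths may use edges in either
direction. The edges $(x,t)$ are called \emph{rungs} and the others
\emph{$F$-edges}. The $F$-edges make each $F$-orbit into a tree, and
distances within an $F$-orbit are measured in this tree. We also write
$\mu$ for the measure on $E$ which is Haar measure on each copy of $X$.

For $x$ in $X$, let $\sigma_{x}$ be the $2$-cell whose boundary starts
at $x$ and reads $utv^{-1}t^{-1}$. This boundary consists of the rungs
$(x,t)$ and $(xu,t)$, the \emph{$u$-side} from $x$ to $xu$, and the
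\emph{$v$-side} from $xt$ to $xtv$. With these cells each orbit is a
copy of the Cayley complex, which is simply connected. Each rung lies on
exactly two cells. The cells $\sigma_{xu^{i}}$, $i \in \Z$, form the
\emph{corridor} of $x$.

The first edge of the $u$-side of $\sigma_{x}$ is $(x,a)$. It occurs
only once on the boundaries of the cells of this corridor, since $u$ is
cyclically reduced and the $v$-sides lie in a different $F$-orbit.
Consequently there is a finite set
$\Omega \subseteq (F \setminus \gen{u}) \cup Ft^{-1}$ such that
\begin{equation}
\label{cor:omega}
\text{the cells other than $\sigma_{x}$ which contain $(x,a)$ are the
$\sigma_{y}$ with $y \in x\Omega$.}
\end{equation}
All elements of $\Omega$ are transverse.

A subset of $X$ or of $E$ is \emph{defined over $X_{m}$} if membership
depends only on the image in $X_{m}$ or in
$X_{m} \times \{ a_{1}, \ldots, a_{n}, t \}$. We then identify it with
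its image, when convenient. Every clopen set is defined over $X_{m}$ for
all large $m$. In particular, the visits of a $u$-orbit to a clopen set
are periodic and have a density.

For a Borel set $D \subseteq E$, a \emph{$D$-invariant measure} is a
Borel probability measure $\nu$ on $X$ such that $\nu(Wc) = \nu(W)$
whenever $W$ is Borel and $W \times \{ c \} \subseteq D$.

\section{Levels}

The following lemma provides $u$-invariant sets which look random from
every neighbouring corridor. It is important that it holds at every
point.

\begin{lemma}
\label{lev:split}
Let $\Sigma$ be a finite set of transverse elements, let $q \geq 1$ and
let $0 < \epsilon < 1/2$. There is a clopen set $L \subseteq X$ with
$Lu = L$ such that, for all $x$ in $X$ and $g$ in $\Sigma$, the density
of $\{ i \in \Z \mid x u^{qi} g \in L \}$ lies between $\epsilon/2$ and
$2\epsilon$.
\end{lemma}

\begin{proof}
Let $Y_{m}$ be the set of left cosets in $X_{m}$ of the image of
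$\gen{u}$. For $g$ in $\Sigma$, let $\mathcal{H}_{g}$ be the family of
subsets of $Y_{m}$ of the form
\[
\{ x u^{qi} g \gen{u} \mid i \in \Z \}, \qquad x \in X_{m}.
\]
These all have the same cardinality $d_{g}$, which is the least
$i \geq 1$ with $u^{qi} \in g \gen{u} g^{-1} N_{m}$. It is
non-decreasing in $m$. If it were bounded, some non-trivial power of $u$
would commute with $gug^{-1}$ modulo every $N_{m}$, and hence in $G$. By
Lemma \ref{cor:transverse}, $d_{g}$ tends to infinity with $m$.

The family $\mathcal{H}_{g}$ has at most $q |Y_{m}|$ members and is
invariant under the transitive left action of $X_{m}$ on $Y_{m}$. So
each point of $Y_{m}$ belongs to at most $qd_{g}$ of its members.

Select the points of $Y_{m}$ independently with probability $\epsilon$.
For each member of $\mathcal{H}_{g}$, consider the event that the
proportion of its points which are selected differs from $\epsilon$ by
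more than $\epsilon/2$. By Hoeffding's inequality, this has probability
at most $2e^{-cd_{g}}$, where $c = \epsilon^{2}/2$. Give it the weight
$e^{-cd_{g}/2}$. The weights $w$ of the events which share a variable
with it have sum at most
\[
d_{g} \sum_{h \in \Sigma} q d_{h} e^{-cd_{h}/2},
\]
which is less than $cd_{g}/8$ for large $m$. For such $m$, the product
of the numbers $1-w$ is at least $e^{-cd_{g}/4}$, and
$2e^{-cd_{g}} \leq e^{-cd_{g}/2} e^{-cd_{g}/4}$. By the general form of
the Lov\'{a}sz local lemma \cite[Lemma 5.1.1]{AS}, there is a selection
for which none of the events occurs. Let $L$ be its pre-image in $X$.
\end{proof}

\begin{prop}
\label{lev:levels}
There are $u$-invariant clopen sets
$X = K_{0} \supseteq K_{1} \supseteq \cdots$, with intersection $K$, a
clopen set $J$ and an integer $\rho \geq 0$ with the following
properties.
\begin{enumerate}
\item Every point is within distance $\rho$, in its $F$-orbit, of the
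set $V = (X \setminus K_{1})t$. Distinct points of $J$ in the same
$F$-orbit are at distance more than $4\rho + 4$. Also,
$J\Omega \subseteq K_{1}$.
\item For each $j \geq 0$, there is $j' > j$ such that the clopen set
\[
W_{j} = \{ x \in J \mid x\Omega \subseteq K_{j} \setminus K_{j'} \}
\]
meets every $u$-orbit.
\item If $g$ is transverse, then $Kg^{-1}$ is null for every finite
measure on $X$ which is invariant under $u$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\epsilon = (4|\Omega| + 4)^{-1}$. Choose increasing finite sets
$\Sigma_{j}$, $j \geq 0$, whose union is the set of transverse elements,
with $\Sigma_{0} = \Omega \cup \{ t^{-1} \}$.

Apply Lemma \ref{lev:split} to $\Sigma_{0}$ with $q=1$, and let $K_{1}$
be the complement of the resulting set. As $2\epsilon|\Omega| < 1/2$,
the set $J' = \{ x \mid x\Omega \subseteq K_{1} \}$ has density at least
$1/2$ on every $u$-orbit. Every $u$-orbit also contains a point $x$ with
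$xt^{-1} \notin K_{1}$, that is, a point of $V$. Compactness now
provides $\rho$.

Take $m$ so large that $J'$ is defined over $X_{m}$ and $N_{m}$ contains
no non-trivial element of $F$ of length at most $4\rho+4$. Join two
points of $X_{m}$ if they differ on the right by such an element. The
degrees in this graph have a bound $\Delta$ independent of $m$. The
$u$-orbits partition $J' \subseteq X_{m}$ into sets with at least
$2\Delta$ elements, if $m$ is large. By Haxell's theorem \cite{Ha}, we
can choose one point from each of these sets so that no two are joined.
Let $J$ be the pre-image of the chosen points. Then the first part holds
and $J$ meets every $u$-orbit.

Suppose that $j \geq 1$, that $K_{j}$ has been defined and that
\[
J_{j} = \{ x \in J \mid x\Omega \subseteq K_{j} \}
\]
meets every $u$-orbit. Choose $m$ such that $J$ and $K_{j}$ are defined
over $X_{m}$, and $q \geq 1$ with $u^{q} \in N_{m}$. Apply Lemma
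\ref{lev:split} to $\Sigma_{j}$ and $q$ to obtain $L$, and put
$K_{j+1} = K_{j} \setminus L$. Since $N_{m}$ is normal, the image of
$xu^{qi}g$ in $X_{m}$ does not depend on $i$. If $x$ is in $J_{j}$, it
follows that $xu^{qi}$ is in $J_{j+1}$ for a set of $i$ of density at
least $1/2$. So the induction continues.

It also follows that, for $g$ in $\Sigma_{j}$, the density of
$K_{j+1}g^{-1}$ on any $u$-orbit is at most $1 - \epsilon/2$ times that
of $K_{j}g^{-1}$. Thus, for every transverse $g$, the density of
$K_{j}g^{-1}$ tends to zero, uniformly over all $u$-orbits. This proves
the third part. Finally, the density of $J_{j}$ on $u$-orbits has a
positive lower bound, for each $j \geq 0$. For large $j'$, the finitely
many sets $K_{j'}g^{-1}$, $g \in \Omega$, therefore fail to cover $J_{j}$
on any $u$-orbit. This is the second part.
\end{proof}

We fix these sets, and we let $B$ be the clopen set of all $F$-edges
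other than the $(x,a)$ with $x$ in $J$. The edges of $B$ will never be
altered. Each point is incident with at most one of the omitted edges,
so each component of $B$ is a tree in which all vertices have degree at
least $2n-1 \geq 3$.

The next result says that $K$ is small in a strong sense. It plays the
part of the thinness condition in \cite{GPS2}.

\begin{prop}
\label{lev:thin}
The set $KG$ is null for every $B$-invariant measure.
\end{prop}

\begin{proof}
We have $Vv = V$, since $tv = ut$. The bi-infinite path through a point
of $V$ which reads $\cdots vvv \cdots$ will be called a \emph{$V$-line}.
It is made of the $v$-sides of cells $\sigma_{y}$ with
$y \notin K_{1}$. By (\ref{cor:omega}) and the inclusion
$J\Omega \subseteq K_{1}$, all of its edges are in $B$.

Let $x$ be any point. At most one omitted edge meets the ball of radius
$2\rho+1$ about $x$ in $xF$. Walk $\rho+1$ steps from $x$, without
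backtracking, into a branch which does not contain that edge. The ball
of radius $\rho$ about the endpoint lies in this branch and meets $V$.
So $x$ is joined to $V$ by a path in $B$ of length at most $2\rho+1$.
A tree with all degrees at least three does not lie within a bounded
distance of a line. Hence every component of $B$ contains two distinct
$V$-lines.

Let $\nu$ be $B$-invariant. Its restriction to $V$ is invariant under
$v$, so the image of this restriction under $y \mapsto yt^{-1}$ is
invariant under $u$. By part 3 of Proposition \ref{lev:levels}, the set
\[
V' = \{ y \in V \mid yt^{-1}g \in K \text{ for some transverse } g \}
\]
is $\nu$-null. So is the union of the components of $B$ which meet $V'$.
We show that this union contains $KG$.

Suppose that $xh$ is in $K$, with $h$ in $G$. Choose $f_{1}, f_{2}$ in
$F$ such that $xf_{1}, xf_{2}$ are points of $V$, in the component of
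$x$, which determine distinct $V$-lines. The elements
$f_{1}vf_{1}^{-1}$ and $f_{2}vf_{2}^{-1}$ have different axes in the
tree of $F$, so they have no common non-trivial power. For at least one
$i$, then, $h\gen{u}h^{-1}$ has trivial intersection with
$f_{i}\gen{v}f_{i}^{-1} = f_{i}t^{-1}\gen{u}tf_{i}^{-1}$. This says that
$g = tf_{i}^{-1}h$ is transverse. As $(xf_{i})t^{-1}g = xh$, the point
$xf_{i}$ is in $V'$.
\end{proof}

\section{A spanning tree in every orbit}

The \emph{level} of a point $x$ is $j$ if $x$ is in
$K_{j} \setminus K_{j+1}$, and it is $-1$ if $x$ is in $K$. It is
constant on $u$-orbits. Notice that we put $K$ at the bottom rather than
at the top.

A point of level $j$ is a \emph{gate} if it belongs to $W_{j+1}$. Thus
every gate is in $J$, each $u$-orbit contains a non-empty periodic set
of gates, and
\begin{equation}
\label{tree:up}
\text{if $x$ is a gate, every point of $x\Omega$ has a higher level
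than $x$.}
\end{equation}
Let $T \subseteq E$ be obtained from the set of all $F$-edges by
replacing $(x,a)$ with the rung $(x,t)$, for every gate $x$.

\begin{thm}
\label{tree:tree}
In every $G$-orbit, the edges of $T$ form a spanning tree.
\end{thm}

\begin{proof}
If $x$ and $xu^{r}$ are consecutive gates on a $u$-orbit, we call the
union of the cells $\sigma_{xu^{i}}$, $0 \leq i < r$, the \emph{block}
of $x$, and we give it the level of $x$. Every cell lies in exactly one
block. The boundary of a block is a simple cycle consisting of two rungs
of $T$ and some $F$-edges. By (\ref{cor:omega}) and (\ref{tree:up}), if
$x$ is a gate, then $(x,a)$ lies on just one cell of the block of $x$,
and every other block containing it has a higher level.

We claim that the ends of $(x,a)$ are joined in $T$, for every gate $x$.
They are joined by the rest of the boundary of the block of $x$. Any
edge of this path which is not in $T$ has the form $(y,a)$, where $y$ is
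a gate of lower level than $x$. As the levels are bounded below, the
claim follows by induction. So each $F$-orbit lies in a single component
of $T$. Every rung joins the same two $F$-orbits as the rungs at the
gates of its corridor. Hence $T$ connects each $G$-orbit.

Suppose that $T$ contains a simple cycle. As the Cayley complex is
simply connected, this cycle is the boundary, modulo $2$, of a finite
non-empty set of cells. A rung which is not in $T$ lies on either none
or two of these cells, so the set is a union of blocks. Let $x$ be the
gate of one of these blocks of highest level. Then $(x,a)$ lies on
exactly one cell of the set, so it belongs to the cycle. But $(x,a)$ is
not in $T$.
\end{proof}

\begin{prop}
\label{tree:parts}
The set $T$ is the disjoint union of an open, non-compact set
$T^{\circ} \supseteq B$ and a non-empty compact set $T^{\infty}$ such
that
\begin{enumerate}
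\item the union of the $G$-orbits which contain an edge of $T^{\infty}$
is null for every $B$-invariant measure,
\item $\mu(T^{\circ} \setminus B) = \mu(J)$,
\item $\mu$ is the only $T^{\circ}$-invariant measure.
\end{enumerate}
\end{prop}

\begin{proof}
The set $T \setminus B$ has exactly one edge with origin $x$ for each
$x$ in $J$, and no others. For $j \geq 0$, those with origin of level
$j$ form a clopen set. Those with origin in $K$ form a compact set,
since the gates in $K$ are the points of $K \cap W_{0}$. Let
$T^{\infty}$ be this compact set together with one further edge of
$T \setminus B$ whose origin is not in $K$. Such an edge exists, because
$\mu(K) = 0 < \mu(J)$. Then $T^{\circ} = T \setminus T^{\infty}$ is open
and is not closed.

The components of $B$ are infinite, so a $B$-invariant measure has no
atoms. The first part now follows from Proposition \ref{lev:thin}, and
the second follows from the first. By the first part and Theorem
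\ref{tree:tree}, a $T^{\circ}$-invariant measure is carried by the
orbits which are connected by $T^{\circ}$. It is therefore invariant
under $G$.
\end{proof}

\section{From trees to homeomorphisms}

We shall put $s(x) = xa$ for $x \notin J$. It remains to define $s$ from
$J$ onto $Ja$. Its graph there will be obtained by moving the ends of
the edges of $T \setminus B$.

We use the following elementary fact. Suppose that $D \subseteq D'$ are
forests with the same vertex set. If each end of each edge of
$D' \setminus D$ is moved within its component of $D$, and $D$ is
replaced by any forest with the same components, then the result is a
forest with the same components as $D'$. To see this, contract the
components of $D$. We call this the \emph{sliding principle}. Here and
below, components are compared as sets of vertices.

Let $D$ be a set of edges defined over $X_{m}$ and let $Z$ be a
component of the finite graph which it determines on $X_{m}$. If $W$ is
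a subset of $X$ defined over $X_{m}$, we write
$|W|_{Z} = |W \cap Z|/|Z|$. For a set of edges $W$, we count instead the
edges with origin in $Z$. The normalized restriction of $\mu$ to the
pre-image of $Z$ is a $D$-invariant measure, which gives $W \subseteq X$
the mass $|W|_{Z}$. A component in $X_{m+1}$ is a covering graph of a
component in $X_{m}$, and so gives the same ratios.

For a compact set $C$ of points or edges, let $C^{(m)}$ be the smallest
set defined over $X_{m}$ which contains it.

\begin{lemma}
\label{hom:counts}
Let $\delta > 0$.
\begin{enumerate}
\item For all large $m$, each component $Z$ of $B$ in $X_{m}$ has more
than $1/\delta$ vertices and satisfies $|J|_{Z} = |Ja|_{Z} > 0$.
\item Let $C \subseteq X$ be compact and null for every $B$-invariant
measure. For all large $m$, each component $Z$ of $B$ in $X_{m}$
satisfies $|C^{(m)}|_{Z} < \delta$.
\item Given finitely many clopen sets $W$ of points or edges, every
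sufficiently large clopen set $D \subseteq T^{\circ}$ has the following
property: for all large $m$, each component $Z$ of $D$ in $X_{m}$
satisfies $\bigl| |W|_{Z} - \mu(W) \bigr| < \delta$ for each $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $B$ in $X$ are infinite, and balls of any fixed radius
embed in $X_{m}$ for large $m$. This gives the statement on sizes. The
edges of $B$ in $Z$ with label $a$ define a bijection from
$Z \setminus J$ to $Z \setminus Ja$, so $|J|_{Z} = |Ja|_{Z}$. If both
were zero, $Z$ would be invariant under $F$ and would contain a
$u$-orbit which misses $J$.

If the second part failed, the measures attached to the offending
components would have a weak limit point which is $B$-invariant and
gives each $C^{(l)}$, and hence $C$, mass at least $\delta$. If the
third failed, it would fail along an increasing sequence of clopen sets
with union $T^{\circ}$. In the same way we would obtain a
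$T^{\circ}$-invariant measure different from $\mu$.
\end{proof}

We first move the edges of $T^{\infty}$. The ratios $|J|_{Z}$ in the
first part of the lemma have a positive lower bound independent of $m$.
Apply the second part to the set of ends of edges of $T^{\infty}$. For
large $m$, each component $Z$ of $B$ in $X_{m}$ is then incident with
fewer than $|J \cap Z|$ edges of $(T^{\infty})^{(m)}$. So we can move
the origins of these edges along paths in $B$ to distinct vertices of
$J \subseteq X_{m}$, and their termini to distinct vertices of $Ja$.
Lift these paths to $X$ and restrict to $T^{\infty}$. We obtain
non-empty compact sets $C^{-} \subseteq J$ and $C^{+} \subseteq Ja$ and
a homeomorphism
\[
\theta : C^{-} \rightarrow C^{+},
\]
whose graph is the result of moving the ends of the edges of
$T^{\infty}$ within their components of $B$. Both $C^{-}$ and $C^{+}$
are null for every $B$-invariant measure.

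The edges of $T^{\circ} \setminus B$ will be used to extend $\theta$
continuously to all of $J$.

\begin{defn}
A \emph{stage} consists of a clopen set $D$ with
$B \subseteq D \subseteq T^{\circ}$, pairwise disjoint clopen sets
$P_{1}, \ldots, P_{k} \subseteq J$, pairwise disjoint clopen sets
$Q_{1}, \ldots, Q_{k} \subseteq Ja$, and a homeomorphism
\[
f : J \setminus \textstyle\bigcup_{r} P_{r} \rightarrow
Ja \setminus \textstyle\bigcup_{r} Q_{r}
\]
which agrees locally with elements of $G$, such that
\begin{enumerate}
\item $B$ and the edges from $x$ to $f(x)$ together form a forest with
the same components as $D$,
\item $\sum_{r} \mu(P_{r}) = \mu(T^{\circ} \setminus D)$,
\item the $P_{r}$ cover $C^{-}$, and
$\theta(C^{-} \cap P_{r}) = C^{+} \cap Q_{r} \neq \emptyset$ for each
$r$,
\item $|P_{r}|_{Z} = |Q_{r}|_{Z} > 0$ for each $r$, all large $m$ and
each component $Z$ of $D$ in $X_{m}$.
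\end{enumerate}
\end{defn}

There is an initial stage with $D = B$, $k=1$, $P_{1} = J$, $Q_{1} = Ja$
and $f$ empty.

\begin{lemma}
\label{hom:step}
Suppose that we are given a stage, a clopen set $D^{+}$ with
$D \subseteq D^{+} \subseteq T^{\circ}$, and $\epsilon > 0$. There is a
stage $(D', P_{i}', Q_{i}', f')$ such that
\begin{enumerate}
\item $D' \supseteq D^{+}$ and $f'$ extends $f$,
\item each pair $(P_{i}', Q_{i}')$ is contained in some pair
$(P_{r}, Q_{r})$, and both of its sets have diameter less than
$\epsilon$,
\item $f'(x)$ is in $Q_{r}$ whenever $x$ is in $P_{r}$ and $f'(x)$ is
defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c = \mu(T^{\circ} \setminus D)$. As $T^{\circ}$ is open and not
compact, $\mu(T^{\circ} \setminus D^{+})$ is positive. Partition $C^{-}$
into non-empty relatively clopen sets $C_{1}, \ldots, C_{l}$, each
contained in one $P_{r}$, such that $C_{i}$ and $\theta(C_{i})$ have
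diameter less than $\epsilon$. Choose pairwise disjoint clopen sets
$U_{i}^{-} \supseteq C_{i}$ and pairwise disjoint clopen sets
$U_{i}^{+} \supseteq \theta(C_{i})$, of diameter less than $\epsilon$
and contained in the corresponding $P_{r}$ and $Q_{r}$. Since $C^{-}$
and $C^{+}$ are null, we may shrink these sets so that all have the same
measure $\eta$, where $0 < l\eta < \mu(T^{\circ} \setminus D^{+})$.
We may then choose a clopen set $D^{++}$ with
$D^{+} \subseteq D^{++} \subseteq T^{\circ}$ and
\begin{equation}
\label{hom:slack}
\mu(D^{+} \setminus D) < c - l\eta < \mu(D^{++} \setminus D).
\end{equation}
Fix $0 < \delta < \eta/3$ such that $(k + 2l + 3)\delta$ is less than
both of the gaps in (\ref{hom:slack}).

By part 3 of Lemma \ref{hom:counts}, there is a clopen set $H$ with
$D^{++} \subseteq H \subseteq T^{\circ}$, on whose components the ratios
of the sets $P_{r}$, $U_{i}^{\pm}$, $D^{+} \setminus D$ and
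$D^{++} \setminus D$ are within $\delta$ of their measures. Choose $m$
so large that this holds in $X_{m}$ and that all of our clopen sets are
defined over $X_{m}$. Components of $D$ are unions of components of $B$.
So, by the first two parts of the lemma, we may also assume that each
component of $D$ in $X_{m}$ has more than $1/\delta$ vertices, and that
the ratios of $(C^{\pm})^{(m)}$ on it are less than $\delta$ and less
than the common ratio of $P_{1}$ and $Q_{1}$.

We now make three choices in each component $Z$ of $H$ in $X_{m}$.

First, we connect $Z$ using very few edges. Let $Z_{1}, \ldots, Z_{b}$
be the components of $D$ in $Z$, so that $b < \delta|Z|$. Choose a
spanning tree in $D$ for each of them, and add a set $\Phi$ of $b-1$
edges of $H \setminus D$ to obtain a spanning tree $S$ of $Z$. Choose
vertices
\[
p_{j} \in (Z_{j} \cap P_{1}) \setminus (C^{-})^{(m)}, \qquad
q_{j} \in (Z_{j} \cap Q_{1}) \setminus (C^{+})^{(m)}.
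\]
For $1 \leq j < b$, the path in $S$ from $p_{j}$ to $q_{j+1}$ spells an
element of $G$. We let $f'$ be translation by this element on the
pre-image of $p_{j}$ in $X$; it maps onto the pre-image of $q_{j+1}$.
The pre-image of $S$ is a disjoint union of copies of $S$. In each copy,
replacing the edges over $\Phi$ by the new edges gives another tree with
the same vertices. Hence $D$ and the new edges form a forest with the
same components as $D \cup \Phi$.

Secondly, we set aside the vertices which will remain unmatched. Both
$U_{i}^{-}$ and $U_{i}^{+}$ have between $(\eta - 2\delta)|Z|$ and
$(\eta + \delta)|Z|$ vertices in $Z$ which have not yet been used, as
origins and termini respectively. These include all of their vertices in
$(C^{-})^{(m)}$ and $(C^{+})^{(m)}$ respectively, of which there are
fewer than $\delta|Z|$. We may therefore choose sets of unused vertices
$P_{i}' \cap Z \subseteq U_{i}^{-}$ and
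$Q_{i}' \cap Z \subseteq U_{i}^{+}$ which contain those special vertices
and have the same cardinality, lying between the bounds just given.

Thirdly, we match the rest. For each $r$, equally many vertices remain
in $P_{r} \cap Z$ and in $Q_{r} \cap Z$, and we pair them in any way.
The total number $M$ of pairs differs from $(c - l\eta)|Z|$ by at most
$(k + 2l + 1)\delta|Z|$. By (\ref{hom:slack}) and the choice of
$\delta$, there is a set $\Psi$ of exactly $M$ edges of
$D^{++} \setminus (D \cup \Phi)$ in $Z$ which contains all edges of
$D^{+} \setminus (D \cup \Phi)$ in $Z$. Assign these edges bijectively
to the pairs. If $e$ is assigned to $(p,q)$, consider the path which
goes in $S$ from $p$ to the origin of $e$, crosses $e$, and goes in $S$
to $q$. On the pre-image of $p$, let $f'$ be translation by the element
which this path spells. The resulting edges are the edges over $e$, with
their ends moved within their components of $D \cup \Phi$.

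Let $D'$ be the union of $D$ and of the pre-images of all the sets
$\Phi$ and $\Psi$. The first condition for a stage follows from the
sliding principle. The second holds because we used one edge for each
vertex added to the domain. The third is clear from the choice of
$P_{i}'$ and $Q_{i}'$. The components of $D'$ in $X_{m}$ are precisely
those of $H$, so the fourth holds too. The three conclusions of the
lemma are immediate from the construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Starting from the initial stage, apply Lemma \ref{hom:step} repeatedly,
with $\epsilon$ tending to zero and with sets $D^{+}$ which exhaust
$T^{\circ}$. Each $P_{r}$ meets $C^{-}$ and each $Q_{r}$ meets $C^{+}$,
so their unions decrease to $C^{-}$ and $C^{+}$. The maps $f$ therefore
increase to a bijection from $J \setminus C^{-}$ to
$Ja \setminus C^{+}$. Let $s$ be this map on $J \setminus C^{-}$, let it
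be $\theta$ on $C^{-}$, and let $s(x) = xa$ for $x \notin J$.

Then $s$ is a bijection of $X$ which agrees locally with elements of $G$
outside the closed null set $C^{-}$. At every stage we have
$s(P_{r}) \subseteq Q_{r}$, and the diameters of the $Q_{r}$ tend to
zero. So $s$ is also continuous at each point of $C^{-}$, and it is a
homeomorphism.

The Schreier graph of $s, a_{2}, \ldots, a_{n}$ consists of $B$ and the
edges from $x$ to $s(x)$, for $x$ in $J$. If we leave out those with $x$
in $C^{-}$, we have the increasing union of the forests of our stages.
This is a forest with the same components as $T^{\circ}$. The edges left
out are those of $T^{\infty}$, with their ends moved within components
of $B \subseteq T^{\circ}$. By the sliding principle and Theorem
\ref{tree:tree}, the Schreier graph is a forest whose components are the
$G$-orbits. This says that $s, a_{2}, \ldots, a_{n}$ generate a free
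action of the free group of rank $n$ with those orbits.
\end{proof}

\section{Surface groups, cohomology and measure equivalence}

\begin{proof}[Proof of Theorem \ref{intro:surface}]
Let $n = 1 - \chi \geq 2$. The group has a presentation
\[
\gen{ a_{1}, \ldots, a_{n}, t \mid t^{-1}a_{1}t = a_{1}w },
\]
where $w = [a_{2},a_{3}] \cdots [a_{n-1},a_{n}]$ if the surface is
orientable and $w = a_{2}^{2} \cdots a_{n}^{2}$ if it is not. The word
$a_{1}w$ is cyclically reduced and involves $a_{2}$, so this is an
admissible extension and Theorem \ref{intro:main} applies. The new
action is minimal because it has the same orbits as the odometer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:ME}]
An admissible extension $G$ is word-hyperbolic, by the combination
theorem \cite{BF}. A word-hyperbolic group which splits as a finite
graph of finitely generated free groups with cyclic edge groups is
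residually finite \cite{Wi}. So $G$ has an odometer, and it is treeable
by Theorem \ref{tree:tree}.

Given $F', F'', u, v$ as in the statement, the group
$\gen{F' * F'', t \mid t^{-1}ut = v}$ is an admissible extension. It is
isomorphic to $(F' *_{u=v} F'') * \Z$. Subgroups of treeable groups are
treeable \cite{Ga1}, and an infinite treeable group is measure
equivalent to a free group \cite{Hj}.
\end{proof}

It is shown in \cite{GPS3} that $\Z^{d}$-odometers are classified up to
orbit equivalence by the set of divisors of the indices $[G : N_{m}]$,
regardless of $d$. For surfaces there is at least one further invariant.

\begin{prop}
The rank $1 - \chi$ in Theorem \ref{intro:surface} is the only possible
one. Odometers of closed surfaces with different negative Euler
characteristics are never orbit equivalent.
\end{prop}

\begin{proof}
An orbit equivalence carries invariant probability measures to invariant
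probability measures. By Gaboriau's theorem \cite{Ga1}, free,
probability measure preserving actions of free groups of different ranks
are not even measurably orbit equivalent.
\end{proof}

Finally, we compare the cohomology of the two actions. As in
\cite{GPS3}, the cohomology of an action of $G$ on $X$ is
$H^{*}(G, C(X,\Z))$, and it is an invariant of continuous orbit
equivalence.

\begin{ex}
Let $G$ be the fundamental group of a closed orientable surface of genus
$g \geq 2$. By Shapiro's lemma, $H^{2}(G, C(X,\Z))$ is the direct limit
of the groups $H^{2}(N_{m}, \Z) \cong \Z$, where the maps are
multiplication by the degrees of the coverings. Thus
\[
H^{2}(G, C(X,\Z)) \cong \textstyle\bigcup_{m} [G : N_{m}]^{-1}\Z,
\]
just as for a $\Z^{2}$-odometer. The second cohomology of an action of a
free group is zero. So the orbit equivalence with an action of the free
group of rank $2g-1$ cannot be made continuous, and it removes the top
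cohomology group entirely.
\end{ex}

\begin{rem}
Our argument needs many $u$-invariant clopen sets, and so says nothing
about an action in which $u$ acts minimally. We do not know whether
every free, minimal action of a surface group on the Cantor set is orbit
equivalent to a free action of a free group. We also do not know whether
the action of the free group in Theorem \ref{intro:main} can be chosen
to be equicontinuous.
\end{rem}

\end{document}
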